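\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[From Boltzmann to fluids at large Reynolds number]{From Boltzmann to incompressible flows and acoustic shocks at large Reynolds number}
\author{Claude}
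\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hard-sphere Boltzmann equation on the torus with Knudsen number $\eps$, for perturbations of a Maxwellian of size $\delta$ in a Sobolev space with polynomial velocity weight of any order $k>2$. The uniform Cauchy theory in these spaces requires $\delta=O(\eps)$, that is, a bounded Reynolds number. Here the Reynolds number grows like a power of $1/\eps$. In two space dimensions we prove global existence and exponential decay for all data of size $\eps^{7/8+}$, and for data of size $\eps^{1/2+}$ whose acoustic part has size $\eps^{7/8+}$. These solutions obey the incompressible Navier-Stokes-Fourier equations for all times, with a cumulated error that tends to zero. In dimensions two and three, for $\eps\ll\delta\le\eps^{1-\gamma}$ and arbitrary smooth data, we identify the strong hydrodynamic limit as long as the incompressible Euler flow is smooth. The sound waves converge, beyond the formation of shocks, to the unique entropy solution of an infinite system of resonantly coupled Burgers equations.
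\end{abstract}

\maketitle

\textbf{Keywords:} Boltzmann equation on the torus; large Reynolds number; global strong solutions; incompressible Euler limit; resonant acoustics; entropy solutions.

\tableofcontents

\section{Introduction}

This article concerns a gas of hard spheres on the torus $\T^d=(\R/2\pi\Z)^d$, $d\in\{2,3\}$, with a small Knudsen number $\eps$. Its density $F(t,x,v)$ solves
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=\frac1\eps Q(F,F)\quad\text{on }\T^d\times\R^3 .
\end{equation}
Velocities are always three-dimensional, and $d=2$ means that $F$ does not depend on $x_3$. The symmetric collision operator is
$$Q(f,g)=\frac12\int_{\R^3\times\mathbb S^2}|v-v_*|\,(f'g'_*+f'_*g'-fg_*-f_*g)\,dv_*\,d\mathbf n,$$
with $v',v'_*=\frac12(v+v_*\pm|v-v_*|\mathbf n)$. We write $F=\mu+h$, where $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

\subsection{The problem and its motivations}
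The size $\delta$ of $h$ is the Mach number, and $\delta/\eps$ is the Reynolds number. Sound crosses the torus in a time of order $1$. Nonlinear effects need a time $1/\delta$, and viscous effects a time $1/\eps$.

Briant, Merino-Aceituno and Mouhot \cite{BMM} proved that, if $\delta/\eps$ is below a small constant, then \eqref{BE} has a global solution which decays like $e^{-\lambda\eps t}$ in our units. They need only slightly more than two velocity moments. Their theorem describes very viscous flows, whereas ordinary gas flows have a large Reynolds number. We ask whether the Cauchy theory survives in that regime, and what the hydrodynamic limit then is.

There are two obstacles. First, nearby fluid solutions may separate exponentially in $\delta t$, so a comparison with a prescribed flow breaks down long before viscosity acts. Second, sound cannot escape from a torus. When $\delta\gg\eps$ it steepens into shocks, and no uniform bound in a space of smooth functions can be expected.

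\subsection{Existing results}
For $\delta=O(\eps)$, uniform global strong solutions were built for small data in \cite{BU,Gu,Br,BMM}. They were built for as long as the Navier-Stokes solution is regular in \cite{DEL,GT,Ge,CGT}. In all these works the Reynolds number is fixed before $\eps\to0$. Renormalized solutions converge to Leray solutions \cite{GS}.

For $\delta\gg\eps$, the incompressible Euler limit was obtained on bounded intervals of the slow time $\delta t$, by expansions \cite{DEL,JK,KL} and by relative entropy \cite{SR}. Bae and Kim \cite{BK} recently obtained it in the whole plane without any expansion, by estimating the vorticity of the Boltzmann solution. Their bounds grow like an iterated exponential of $\delta t$. This is the closest earlier work to our first two theorems.

The limits from \eqref{BE} to flows with shocks in \cite{Yu,HWWY,CKK} concern one space variable. See also the recent preprint \cite{GD}, whose text was not available to us. The resonant equations for weak sound waves were derived formally in \cite{MR,HMR}. In one dimension they were justified for weak solutions in \cite{DM,Sc1} and solved globally in \cite{QX}. In several dimensions they were studied before shocks form \cite{JMR,Sc2}, or with viscosity \cite{Ma,Da,JL}. We know of no justification past shock formation for general data in several dimensions.

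\subsection{Our contributions and strategy}
We prove three results.
\begin{itemize}
\item For $d=2$, strong solutions are global for Mach numbers up to $\eps^{1/2+}$ (Theorem \ref{th1}).
\item The incompressible equations hold during the whole life of these solutions (Theorem \ref{th2}).
\item For $d=2,3$ and arbitrary smooth data, the complete limit, shocks included, is given by the incompressible Euler equations and the resonant system of \cite{HMR}. We show that the latter has a unique entropy solution (Theorem \ref{th3}).
\end{itemize}

The global theory makes no comparison with a given flow. If the fluid variables are much smaller than $\sqrt\eps$ in $L^\infty$, collisions damp all frequencies above $\eps^{-1/2}$, and \eqref{BE} reduces to a fluid system with a quadratic nonlinearity. We then recover the $L^\infty$ bound from quantities that are almost conserved for all times. These are the enstrophy, the Lebesgue norms of the entropy, and the acoustic energy. The last one is the main point, because it must stay much smaller than the energy of the vortices. A Strichartz estimate turns it into an $L^\infty$ bound.

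The limit with shocks rests on an arithmetic fact. Up to a smoothing operator, resonances couple the directions of propagation only within finite clusters. As a consequence, only finitely many directions carry shocks on a bounded time interval. We treat those in $L^1$ and the others in $L^2$.

Several tools are borrowed.
\begin{itemize}
\item The treatment of polynomial weights is that of \cite{GMM,BMM}.
\item Compensating functions come from \cite{Ka}, and the decomposition around the local Maxwellian from \cite{LYY}.
\item Weighted vorticities and thermally corrected velocities appear in \cite{MS,Al}.
\item Subtracting the incompressible pressure from the sound follows \cite{Li}, and cubic corrections of the energy are normal forms in the sense of \cite{Sh}.
\item Filtering comes from \cite{Sc2}, and the decomposition of sound along primitive lattice vectors is used in \cite{Ma}.
\item Our cluster lemma is modelled on the separation lemmas for lattice points in \cite{Bo}.
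\end{itemize}

\subsection{Organization of the article}
Section \ref{s2} contains the notations and the statements. Section \ref{s3} reduces \eqref{BE} to a fluid system. Section \ref{s4} proves the two global results, and Section \ref{s5} proves the limit with shocks.

\section{Main results}\label{s2}

\subsection{Notations}
\textbf{Function spaces.} We set $\ell=\sqrt\eps$ and $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$. We write $\|\cdot\|$ for the norm of $L^2(\T^d)$ and $f[\xi]$ for Fourier coefficients, and
$$\|f\|_{X^n}=\|\langle\ell\nabla\rangle^nf\|,\qquad\|f\|_Y=\sum_{j\le4}\ell^j\|\nabla^jf\|_{L^\infty}.$$
For a space $X$ of functions of $x$, we put $\|h\|_{L^1_kX}=\int\langle v\rangle^k\|h(\cdot,v)\|_X\,dv$. We fix $k>2$ and work in $\mathcal E=L^1_kH^m$. A \emph{solution} of \eqref{BE} is a function $F=\mu+h$ with $h\in C_t(\mathcal E)\cap L^1_{t,\mathrm{loc}}(L^1_{k+1}H^m)$.

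\textbf{Fluid variables.} The velocity, pressure and entropy fluctuations of $h$ are
$$U[h]=(u,p,b)=\int_{\R^3}\Big(v,\frac{|v|^2}3,\frac{|v|^2-5}5\Big)h\,dv\in\R^3\times\R\times\R .$$
A datum $h_{in}\in\mathcal E$ is \emph{admissible} if $\mu+h_{in}\ge0$ and $\int U[h_{in}]\,dx=0$. For $W=(u,p,b)$ and $W'=(u',p',b')$ we define
\begin{align*}
(W,W')&=\int_{\T^d}u\cdot u'+\tfrac35pp'+bb',\qquad AW=(\nabla p,\ \tfrac53\dv u,\ 0),\\
B(W,W')&=(u\cdot\nabla u'+b\nabla p',\ \ u\cdot\nabla p'+\tfrac23p\dv u',\ \ u\cdot\nabla b'),\\
\cV W&=(\nu\Delta u+\tfrac\nu3\nabla\dv u,\ \ \tfrac23\kappa\Delta p,\ \ \kappa\Delta b).
\end{align*}
Here $\nu,\kappa>0$ are the Chapman-Enskog viscosity and thermal diffusivity.

The operator $A$ is skew-adjoint. Its kernel consists of the fields $(w,\bar p,b)$ with $\dv w=0$ and $\bar p$ constant. Let $\PP$ be the orthogonal projector onto this kernel and $\QQ=I-\PP$. Both commute with $\cV$. On vector fields, $\PP$ also denotes the Leray projector. In the slow time $\tau=\delta t$, the incompressible Navier-Stokes-Fourier system for $z=(w,0,b)$ reads
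\begin{equation}\label{NSF}
\partial_\tau z+\PP B(z,z)=\frac\eps\delta\,\cV z .
\end{equation}
We call \emph{Euler system} the same system with zero right-hand side.

\textbf{Sound waves.} Let $c_s=\sqrt{5/3}$, and let $\cP$ be the set of primitive vectors of $\Z^d$. For $\omega\in\cP$ put $\hat\omega=\omega/|\omega|$ and $\mathbf e_\omega=(\hat\omega,c_s,0)$. Every real field $a=\QQ a$ has a unique orthogonal decomposition with real profiles $a_\omega(\theta)$ of zero mean on $\T$:
$$a=\sum_{\omega\in\cP}a_\omega(\omega\cdot x)\,\mathbf e_\omega,\qquad e^{-tA}a=\sum_{\omega\in\cP}a_\omega(\omega\cdot x-c_s|\omega|t)\,\mathbf e_\omega .$$

\subsection{Global existence and hydrodynamics in two dimensions}

\begin{theorem}\label{th1}
Let $d=2$, $k>2$ and $0<\sigma\le1/8$. There exist $m\in\mathbb N$ and $\eps_0,\lambda,C>0$ with the following property. Let $\eps\le\eps_0$ and $\eps\le\delta\le\eps^{1/2+\sigma}$, and let $h_{in}$ be admissible with
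$$\|h_{in}\|_{\mathcal E}\le\delta,\qquad\|\QQ U[h_{in}]\|\le\eps^{7/8+\sigma}.$$
Then \eqref{BE} has a unique global solution. It is nonnegative, and
$$\|h(t)\|_{L^1_kX^m}\le C\delta e^{-\lambda\eps t}\quad\text{for all }t\ge0 .$$
\end{theorem}

\begin{theorem}\label{th2}
For the solution of Theorem \ref{th1}, put $z_\eps=(w_\eps,0,b_\eps)=\delta^{-1}\PP U[h](\tau/\delta)$.
\begin{enumerate}
\item For every smooth $\varphi=(\varphi_u,0,\varphi_b)$ with $\dv\varphi_u=0$,
$$\sup_{\tau\ge0}\Big|(z_\eps(\tau)-z_\eps(0),\varphi)-\int_0^\tau\Big(z_\eps,\,w_\eps\cdot\nabla\varphi+\frac\eps\delta\cV\varphi\Big)d\tau'\Big|\le C\frac{\delta}{\sqrt\eps}\|\varphi\|_{C^2}.$$
\item Let $\eps\to0$ and $\delta/\eps\to\infty$, and let $\tau_\eps\ge0$ be arbitrary. Then the horizontal part of $w_\eps(\tau_\eps+\cdot)$ converges along a subsequence, in $C_{\mathrm{loc}}([0,\infty);L^2)$, to a weak solution of the planar Euler equations in $L^\infty(0,\infty;H^1)$.
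\end{enumerate}
\end{theorem}

\begin{remark}
If $\delta\le c\,\eps^{7/8+\sigma}$, the data need no preparation. If the acoustic part is $O(\delta^2)$, as for the usual well-prepared data, all scalings $\eps=\delta^q$ with $1\le q<2$ are covered. The error $\delta/\sqrt\eps$ is the square root of the product of the Mach and Reynolds numbers. We do not know whether the exponents $1/2$ and $7/8$ are optimal.
\end{remark}

\subsection{The hydrodynamic limit beyond shock formation}
Given $z=(w,0,b)$ with $\dv w=0$, the resonant system is
\begin{equation}\label{RS}
\partial_\tau a_\omega+\tfrac23|\omega|\,\partial_\theta(a_\omega^2)+(\cK_za)_\omega=0,\qquad\omega\in\cP,
\end{equation}
where
\begin{equation}\label{K}
(\cK_za)_\omega[n]=in\sum(\hat\omega\cdot\hat\omega')\Big(\omega\cdot w[j]+\frac{c_s}2|\omega|\,b[j]\Big)a_{\omega'}[n'].
\end{equation}
The sum runs over $(n',\omega')\ne(n,\omega)$ with $n'|\omega'|=n|\omega|$, and $j=n\omega-n'\omega'$.

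An \emph{entropy solution} is a field $a\in C([0,T];L^2)$ with two properties. Each $a_\omega$ is a bounded Kruzhkov solution of its equation, with $(\cK_za)_\omega$ regarded as a source. After finitely many directions are removed, $a$ belongs to $L^\infty(0,T;H^2)$.

\begin{theorem}\label{th3}
Let $d\in\{2,3\}$ and $k>2$. There exist $\gamma>0$ and $m\in\mathbb N$ with the following property. Let $\eps\to0$, with $\delta/\eps\to\infty$ and $\delta\le\eps^{1-\gamma}$. Let $h_{in}$ be admissible data such that $h_{in}/\delta\to h_*$ in $\mathcal E$. Let $z\in C([0,T];H^m)$ solve the Euler system with datum $\PP U[h_*]$. Then:
\begin{enumerate}
\item System \eqref{RS} has a unique entropy solution $a$ on $[0,T]$ with datum $\QQ U[h_*]$.
\item For small $\eps$, equation \eqref{BE} has a unique solution on $[0,T/\delta]$. It is nonnegative, and
$$\sup_{0\le\tau\le T}\big\|\delta^{-1}U[h](\tau/\delta)-z(\tau)-e^{-\tau A/\delta}a(\tau)\big\|\longrightarrow0 .$$
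\end{enumerate}
\end{theorem}

\begin{remark}
The time $T$ is arbitrary if $d=2$, and also if the initial velocity is a gradient. If $z=0$, every nonzero profile solves the inviscid Burgers equation, so shocks do form. The exponent $\gamma$ is a small absolute constant that we have not optimized. For $d=3$ we do not claim global existence.
\end{remark}

\section{The kinetic part: reduction to a quadratic fluid system}\label{s3}

In this section $d\in\{2,3\}$, $0<\sigma\le1/8$ and $m\ge10$. The datum is admissible, and
$$\|h_{in}\|_{\mathcal E}\les\delta,\qquad\eps\le\delta\le\ell^{d/2}\eps^\sigma .$$
The parameter $\eps$ is small. The constants $c$, $C$ and those in $\les$ never depend on $\eps$ or $\delta$. In Sections \ref{s3} and \ref{s4} they do not depend on the time interval either.

\subsection{Strategy and tools}
We first remove the polynomial tails and the initial layer. We then control high frequencies, and finally the error in the Chapman-Enskog closure.

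By the Cauchy-Schwarz inequality, $\sum_\xi|f[\xi]|\les\ell^{-d/2}\|f\|_{X^2}$. Hence $X^n$, $n\ge2$, is an algebra with constant $C\ell^{-d/2}$, and $\|f\|_Y\les\ell^{-d/2}\|f\|_{X^6}$. Also $\|ff'\|_{X^n}\les\|f\|_Y\|f'\|_{X^n}$ for $n\le4$. We use freely Moser's inequalities for the $L^2$ norm of $\nabla^j$ of a product or a composition.

Let $\mathcal Lh=2Q(\mu,h)$. The following facts are in \cite[Section 4]{GMM} and \cite[Propositions 3.2, 3.6 and Lemma 4.4]{BMM}. For $k>2$ one can write $\mathcal L=\mathcal A+\mathcal B$, where $\mathcal A$ is an integral operator in $v$ with a bounded, compactly supported kernel. If $(\partial_t+v\cdot\nabla)f=\eps^{-1}\mathcal Bf+f_1$, then
\begin{equation}\label{diss}
\frac d{dt}\|f\|_{L^1_kX}\le-\frac c\eps\|f\|_{L^1_{k+1}X}+\|f_1\|_{L^1_kX}.
\end{equation}
This holds for $X=L^2$, hence for $H^m$ and $X^m$, since Fourier multipliers commute with the equation. If $X$ is an algebra with constant $C_X$, then
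\begin{equation}\label{Qest}
\|Q(f,f')\|_{L^1_kX}\les C_X\big(\|f\|_{L^1_{k+1}X}\|f'\|_{L^1_kX}+\|f\|_{L^1_kX}\|f'\|_{L^1_{k+1}X}\big).
\end{equation}

In $L^2(\mu\,dv)$, with norm $|\cdot|$, put $Lg=-\mu^{-1}\mathcal L(\mu g)$ and $\Gamma(f,g)=\mu^{-1}Q(\mu f,\mu g)$. Let $\pi_L$ be the orthogonal projector onto $\ker L=\mathrm{span}(1,v,|v|^2)$, and let $g^\perp=g-\pi_Lg$. A subscript $\pm$ on a norm means that the weight $\langle v\rangle^{\pm1/2}$ is inserted. Norms in $x$ of $g$ are taken with values in $L^2(\mu\,dv)$. Classically (see \cite{LYY,Gu}), $L$ is self-adjoint, $\pi_L\Gamma=0$, and
\begin{equation}\label{Gam}
\langle Lg,g\rangle\ge c|g^\perp|_+^2,\qquad|\Gamma(f,g)|_-\les|f|_+|g|+|f||g|_+ .
\end{equation}

\subsection{Polynomial tails and the initial layer}
As in \cite{BMM} we write $h=h^0+\mu g$, with $h^0(0)=h_{in}$, $g(0)=0$ and
\begin{align}
(\partial_t+v\cdot\nabla)h^0&=\eps^{-1}\big(\mathcal Bh^0+Q(h^0+2\mu g,h^0)\big),\label{h0}\\
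(\partial_t+v\cdot\nabla)g+\eps^{-1}Lg&=\eps^{-1}\Gamma(g,g)+S,\qquad S=\eps^{-1}\mu^{-1}\mathcal Ah^0.\label{g}
\end{align}
We put $U=U[\mu g]$, which is a set of coordinates for $\pi_Lg$.

\begin{lemma}\label{layer}
The solution exists, is unique and is nonnegative as long as $\|g\|_{X^m}\le\ell^{d/2}\eps^{\sigma/2}$, and slightly beyond. This includes $[0,1]$, where
\begin{equation}\label{lay}
\|g\|_{H^m}+\|h\|_{\mathcal E}\les\delta,\qquad\|U[h](t)-e^{-tA}U[h_{in}]\|\les\ell\delta .
\end{equation}
There is $t_0\in[\frac12,1]$ with $\|g^\perp(t_0)\|_{H^m}\les\ell\delta$. For $t\ge t_0$, as long as the bound on $g$ holds,
\begin{equation}\label{neg}
\|h^0\|_{\mathcal E}+\|S\|_{H^m}+\Big|\int U\,dx\Big|\le\eps^{20}e^{-2t}.
\end{equation}
\end{lemma}

\begin{proof}
The linear part of \eqref{h0}--\eqref{g} is triangular. On a time interval of length $\eps$, use the norm
$$\sup_t\big(\|h^0\|_{L^1_kX^m}+\|g\|_{X^m}\big)+\frac1\eps\int\|h^0\|_{L^1_{k+1}X^m}\,dt+\Big(\frac1\eps\int\|g\|_{X^m,+}^2\,dt\Big)^{1/2}.$$
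By \eqref{diss}--\eqref{Gam}, the quadratic terms give a bilinear Duhamel map of norm $O(\ell^{-d/2})$. The contraction principle therefore applies to data of size $c\ell^{d/2}$. While the bound on $g$ holds, \eqref{diss} and \eqref{Qest} give $\|h^0\|_{L^1_kX^m}\les\delta e^{-ct/\eps}$, so the construction can be repeated. This decay and the conservation of $\int U[h]\,dx$ give \eqref{neg}.

If $h'$ is another solution and both are $o(\ell^{d/2})$ in $L^1_kX^m$, then
$$\frac d{dt}\|h-h'\|_{L^1_kX^m}\le C_\eps\big(1+\|h+h'\|_{L^1_{k+1}X^m}\big)\|h-h'\|_{L^1_kX^m}.$$
Uniqueness follows by continuity in time.

For positivity, let $F_\pm$ be the positive and negative parts of $F$, and let $Q^+$ be the gain term. Then $-Q^+(F,F)\le2Q^+(F_+,F_-)$. Conservation of energy in a collision cancels the loss term, and leaves
$$\frac d{dt}\iint\langle v\rangle^2F_-\les\eps^{-1}\|F\|_{L^1_3L^\infty}\iint\langle v\rangle^2F_- .$$
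Hence $F_-=0$.

On $[0,1]$, assume first that $\|g\|_{H^m}\le\eps^{-\sigma/4}\delta$. Using \eqref{diss} with $X=H^m$, we get $\|h^0\|_{\mathcal E}\les\delta$ and $\int\|h^0\|_{L^1_{k+1}H^m}\,dt\les\eps\delta$. Thus $\int\|S\|_{H^m}\,dt\les\delta$. By \eqref{Gam},
$$\frac d{dt}\|g\|_{H^m}^2+\frac c\eps\|g^\perp\|_{H^m,+}^2\les\frac1\eps\|g\|_{H^m}^4+\|S\|_{H^m}\|g\|_{H^m}.$$
Since $\|g\|_{H^m}^2\le\eps$, we obtain $\|g\|_{H^m}\les\delta$ and $\int_0^1\|g^\perp\|_{H^m}^2\les\eps\delta^2$. This removes the assumption and provides $t_0$. Finally, the local conservation laws give $\|(\partial_t+A)U[h]\|\les\|\nabla g^\perp\|+\|h^0\|_{L^1_{k+1}H^1}$, which proves \eqref{lay}.
\end{proof}

From now on we work on an interval $[t_0,t_1]$. We set
$$y(t)=\ell^{-1}\|U(t)\|_Y,\qquad D(t)=\|\langle\nabla\rangle g(t)\|_{X^{m-1}}+\eps^5e^{-t},$$
and we assume, for all times and all subintervals $I$ of length at most $1$,
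\begin{equation}\tag{H}\label{H}
\|g\|_{X^m}\le\ell^{d/2}\eps^{\sigma/2},\qquad\|y\|_{L^4(I)}\le\eps^{\sigma/2}.
\end{equation}
In particular $\ell y\les\eps^{\sigma/2}$ and $D\les\ell^{d/2-1}\eps^{\sigma/2}$ at every time.

\subsection{Damping of high frequencies}

\begin{lemma}\label{damp}
Under \eqref{H},
\begin{align}
\|g(t)\|_{X^m}^2&\les\delta^2e^{-ct}+\int_{t_0}^te^{-c(t-s)}\|U\|^2\,ds,\label{da}\\
D(t)^2&\les\delta^2e^{-ct}+\int_{t_0}^te^{-c(t-s)}\|\nabla U\|^2\,ds.\label{db}
\end{align}
Suppose moreover that $1\le K\le1/\ell$ and $\|U\|_{L^\infty}\le\delta'$ on $[t_0,t_1]$, where $\delta\le\delta'\le c\min(\eps K,\ell^{d/2})$. Then
\begin{equation}\label{dc}
\|\langle\nabla/K\rangle^mg\|\les\delta' .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: one Fourier mode.} Let $\xi\ne0$ and $v_\xi=v\cdot\xi/|\xi|$. Consider the skew-adjoint operator of finite rank
$$\mathsf Sf=\pi_L(v_\xi f^\perp)-(v_\xi\pi_Lf)^\perp+c_1\big(\langle f,v_\xi\rangle-\langle f,1\rangle v_\xi\big).$$
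For $f=\rho+u\cdot v+\frac12\vartheta(|v|^2-3)$ we have
$$\mathrm{Re}\langle\mathsf S(v_\xi f),f\rangle=|(v_\xi f)^\perp|^2+c_1\big(\mathrm{Re}\,(\rho+\vartheta)\bar\rho-|u\cdot\xi|^2/|\xi|^2\big).$$
The first term controls $|u|^2+|\vartheta|^2$. So for small $c_1$ and all $f$,
$$\mathrm{Re}\langle\mathsf S(v_\xi f),f\rangle\ge c|\pi_Lf|^2-C|f^\perp|^2.$$
Put $f=g[\xi]$, $\beta=\eps|\xi|^2/(1+\eps^2|\xi|^2)$ and $\cH_\xi=|f|^2-c_2\beta|\xi|^{-1}\langle i\mathsf Sf,f\rangle$, with $\cH_0=|f|^2$. Note that $\beta\le1/\eps$ and $\beta/|\xi|\le\sqrt{\eps\beta}$. For small $c_2$ we therefore have $\cH_\xi\simeq|f|^2$ and, by Young's inequality,
$$\frac d{dt}\cH_\xi+c\beta|f|^2+\frac c\eps|f^\perp|_+^2\les\frac1\eps|\Gamma(g,g)[\xi]|_-^2+|S[\xi]||f|.$$

\textbf{Step 2: summation.} Let $\chi(\xi)=\langle\xi/K\rangle^m$, or let $\chi=\langle\xi\rangle\langle\ell\xi\rangle^{m-1}$ and $K=1/\ell$. Write $\|f\|_\chi=\|\chi(\nabla)f\|$ and $\cH=\sum\chi^2\cH_\xi$.

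We split $\Gamma(g,g)=\Gamma(\pi_Lg,\pi_Lg)+\Gamma(g^\perp,g+\pi_Lg)$. We use Moser's inequality for the first term. For the second we use $\chi(\xi+\xi')\les\chi(\xi)+\chi(\xi')$ and \eqref{Gam}. This gives
$$\|\Gamma(g,g)\|_{\chi,-}\les\big(\|U\|_{L^\infty}+\ell^{-d/2}\|g^\perp\|_{X^m,+}\big)\|g\|_\chi+\eps^{\sigma/2}\|g^\perp\|_{\chi,+}.$$
Since $\beta\ge\eps K^2/2$ for $|\xi|\ge K$, we obtain
\begin{multline}\label{HH}
\frac{d\cH}{dt}+c\eps K^2\cH+\frac c\eps\|g^\perp\|_{\chi,+}^2\\
\les\eps K^2\|\mathbf 1_{|\xi|\le K}U\|_\chi^2+\frac1\eps\big(\|U\|_{L^\infty}^2+\ell^{-d}\|g^\perp\|_{X^m,+}^2\big)\cH+\eps^{10}e^{-4t}.
\end{multline}

\textbf{Step 3: conclusion.} Take first $\chi=\langle\ell\xi\rangle^m$. By \eqref{H}, the term containing $g^\perp$ on the right is absorbed. Moreover $\eps^{-1}\|U\|_{L^\infty}^2\le y^2$ has integral at most $\eps^\sigma$ on unit intervals. Gr\"onwall's lemma gives \eqref{da}.

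Integrating the same inequality on a unit interval gives $\int_I\eps^{-1}\ell^{-d}\|g^\perp\|_{X^m,+}^2\les\eps^\sigma$. So Gr\"onwall's lemma also applies to the second weight. With Poincar\'e's inequality and \eqref{neg}, it gives \eqref{db}.

For \eqref{dc}, take $\chi=\langle\xi/K\rangle^m$. Both parts of the middle term on the right of \eqref{HH} are absorbed as long as $\cH\ll\ell^d$. We conclude by continuity.
\end{proof}

For a parameter $\lambda\in[0,1]$, define
$$\cN^2=\sum_{n\in\mathbb N}\ \sup_{[n,n+1]\cap[t_0,t_1]}e^{2\lambda\eps t}D^2 .$$
By \eqref{db} and \eqref{H}, with constants independent of $\lambda$,
\begin{equation}\label{N}
\cN^2\les\delta^2+\int_{t_0}^{t_1}e^{2\lambda\eps t}\|\nabla U\|^2\,dt,\qquad\|e^{\lambda\eps t}(1+y)^2D\|_{L^2_t}\les\cN .
\end{equation}

\subsection{The Chapman-Enskog remainder}
Let $\mu(1+\cM(U))$ be the Maxwellian with the same mass, momentum and energy as $\mu(1+g)$. Near $U=0$, the map $\cM$ is smooth with values in every $L^2(\langle v\rangle^n\mu)$. It satisfies $\cM=\pi_Lg+O(|U|^2)$ and $L\cM=\Gamma(\cM,\cM)$. Define $r=r^\perp$ and $R$ by
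$$g=\cM(U)+G+r,\qquad G=-\eps L^{-1}(v\cdot\nabla\pi_Lg)^\perp,\qquad R=\ell^3(1+y)D+\|r\|_{X^3}.$$

\begin{lemma}\label{rem}
Under \eqref{H}, $\|e^{\lambda\eps t}R\|_{L^2_t}\les\ell^3\cN+\eps\delta$.
\end{lemma}

\begin{proof}
Projecting \eqref{g} on $(\ker L)^\perp$ gives
$$\partial_tr+(v\cdot\nabla r)^\perp+\eps^{-1}Lr=\eps^{-1}\Gamma(2\cM+2G+r,r)+f,$$
where
$$f=\eps^{-1}\Gamma(2\cM+G,G)-\big[(\partial_t+v\cdot\nabla)(\cM-\pi_Lg+G)\big]^\perp+S^\perp .$$
We have the bounds
$$\|\cM\|_{Y,+}\les\ell y,\quad\|G\|_{Y,+}\les\ell,\quad\|G\|_{X^3,+}\les\eps D,\quad\|\nabla_{t,x}U\|_{X^4}\les D,\quad\|r\|_{X^3}\les\|g\|_{X^m}.$$
Hence $\|f\|_{X^3,-}\les\ell(1+y)D$ and $\|\Gamma(2\cM+2G+r,r)\|_{X^3,-}\les\eps^{\sigma/2}\|r\|_{X^3,+}$. The transport term is skew-adjoint, so
$$\frac d{dt}\|r\|_{X^3}^2+\frac c\eps\|r\|_{X^3}^2\les\eps^2(1+y)^2D^2 .$$
Lemma \ref{layer} gives $\|r(t_0)\|_{X^3}\les\ell\delta$. We integrate in time and use \eqref{N}.
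\end{proof}

\subsection{The fluid system}
Let $\rho$, $\mathsf u$, $\mathsf T$ be the density, velocity and temperature of $\mu(1+g)$. We set
$$V=\Psi(U)=\Big(\mathsf u,\ \tfrac52\big((\rho\mathsf T)^{2/5}-1\big),\ \rho^{-1}(\rho\mathsf T)^{3/5}-1\Big).$$
Then $\Psi'(0)=I$. In these variables the compressible Euler equations are exactly $\partial_tV+AV+B(V,V)=0$. To decouple the viscous terms we put
$$W=V+\eps JV,\qquad J(u,p,b)=(-\kappa\nabla b,\ 0,\ \tfrac25\kappa\dv u).$$
By \eqref{H} and Moser's inequalities,
\begin{equation}\label{WU}
\begin{gathered}
\|W\|_Y\les\ell(1+y),\qquad\|W\|+\|\nabla W\|_{X^{m-2}}\les D,\qquad\|W\|_{X^{m-1}}\les\|g\|_{X^m},\\
\|W-U\|\les\|U\|_{L^\infty}\|U\|+\eps D,\qquad\|U\|\les\|W\|+\eps D,\\
\|\nabla U\|\les\|\nabla W\|+\ell D,\qquad\|U\|_Y\les\|W\|_Y+\ell^{2-d/2}D .
\end{gathered}
\end{equation}

Let $\|\cdot\|_*$ be the norm of $L^{n_*}$, where $n_*=3$ if $d=3$, and $1-2/n_*=\sigma/2$ if $d=2$. Sobolev's inequality and duality give
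\begin{equation}\label{prod}
\|ff'\|\les\|f\|_*\|f'\|_{H^1},\qquad\|ff'\|_{H^{-1}}\les\|f\|_*\|f'\|.
\end{equation}
By interpolation, $\|\nabla U\|_*$, $\|\nabla V\|_*$ and $\|\nabla W\|_*$ are $O(\eps^{-\sigma/4}D)$ if $d=2$, and $O(\ell^{-1/2}D)$ if $d=3$. In both cases they are $O(\eps^{\sigma/4})$.

\begin{prop}\label{fluid}
Under \eqref{H}, there is a quadratic map $q$ with constant coefficients such that
\begin{equation}\label{W}
\partial_tW+AW+B(W,W)=\eps\cV W+E,\qquad E=\eps q(\nabla W)+\tilde E,
\end{equation}
where $\|\tilde E\|_{H^{-1}}\les R$ and $\|E\|_{X^1}\les R/\ell$. Consequently $\dot W:=\partial_tW+AW$ satisfies $\|\dot W\|_{X^1}\les R/\eps$.
\end{prop}

\begin{proof}
Take the moments of \eqref{g}. The Maxwellian contributes the Euler flux. The term $G$ contributes $\eps\cV_0U$, where $\cV_0$ is the classical linearized Navier-Stokes-Fourier operator:
$$\cV_0(u,p,b)=\big(\nu\Delta u+\tfrac\nu3\nabla\dv u,\ \tfrac53\kappa\Delta(b+\tfrac25p),\ \kappa\Delta(b+\tfrac25p)\big).$$
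Hence $\partial_tV+AV+B(V,V)=\eps\cV_0V+E_0$, with
$$E_0=\Psi'(U)\big(\eps\cV_0U-\dv U[v\mu r]+U[\mu S]\big)-\eps\cV_0V .$$
One checks directly that $\cV=\cV_0+AJ-JA$. So \eqref{W} holds with
$$E=E_0+\eps JE_0+\eps^2(J\cV_0-\cV J)V+\eps B(JV,V)+\eps B(W,JV)-\eps JB(V,V).$$

Call $f$ \emph{small} if $\|f\|_{X^2}\les R$. Call \emph{acceptable} a sum of terms $\nabla f$ and $ff'$, where $f$ is small and
$$\|f'\|_*+\ell\|f'\|_{L^\infty}+\ell^2\|\nabla f'\|_{L^\infty}\les1 .$$
By \eqref{prod}, an acceptable term is $O(R)$ in $H^{-1}$ and $O(R/\ell)$ in $X^1$. The factor $f'$ may be $1$, $\nabla U$, $\nabla V$ or $\nabla W$, multiplied by a smooth function of $U$.

By Leibniz's rule, with $O(\cdot)$ denoting smooth functions of $U$,
$$E_0=\eps q_0(\nabla V)+\nabla f_1+f_2\nabla U+\Psi'(U)U[\mu S],\qquad f_i=\eps O(U)\nabla U+O(1)U[v\mu r].$$
Here $q_0$ has constant coefficients and $\|f_i\|_{X^3}\les R$. So $E_0-\eps q_0(\nabla V)$ is acceptable, and $\|E_0\|_{X^2}\les R/\ell$.

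The functions $\eps E_0$, $\eps^2\nabla^2V$, $\eps B(V,V)$ and $\eps W\otimes JV$ are small. Moreover $\eps B(W,JV)$ is a derivative of the last one plus a term $\eps\nabla W\nabla V$. Thus $E$ is acceptable, up to constant-coefficient terms $\eps\nabla V\nabla V$ and $\eps\nabla W\nabla V$. In these we replace $\nabla V$ by $\nabla W$. The error is $\eps^2\nabla^2V$ times $\nabla V$ or $\nabla W$, which is acceptable.

Finally $\eps\|q(\nabla W)\|_{X^1}\les\eps(1+y)D$, and $B(W,W)$ and $\eps\cV W$ are $O(\ell(1+y)D)$ in $X^1$.
\end{proof}

\section{An \textit{a priori} estimate for planar flows: proof of Theorems \ref{th1} and \ref{th2}}\label{s4}

\subsection{Description of the problem and notations}
Here $d=2$, the data are as in Theorem \ref{th1}, and $m\ge6+20/\sigma$. We assume \eqref{H} on $[t_0,t_1]$ and improve it. We write
$$W=(u,p,b)=z+a,\qquad z=\PP W=(w,\bar p,b),\qquad a=\QQ W=(a_u,a_p,0).$$
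The function $\varrho=(1+\frac25p)^{3/2}$ satisfies
\begin{equation}\label{rho}
\partial_t\varrho+\dv(\varrho u)=\varsigma:=\varrho'(p)\big(\tfrac23\eps\kappa\Delta p+E_p\big).
\end{equation}
Let $M=\eps^{-\sigma/40}$, and let $f_\flat$ be a smooth Fourier truncation of $f$ at frequency $M/\ell$. The high frequencies contribute $O(\ell^{-1}M^{6-m}\|f\|_{X^{m-1}})$ to $\|f\|_Y$. By the choice of $m$,
\begin{equation}\label{bern}
\|f\|_Y\les M^4\|f_\flat\|_{L^\infty}+\|f\|_{X^{m-1}}.
\end{equation}

\subsection{The total energy}

\begin{prop}\label{energy}
For a small fixed $\lambda>0$,
\begin{equation}\label{en}
\|g\|_{X^m}\les\delta e^{-\lambda\eps t},\qquad\cN\les\delta/\ell,\qquad\|e^{\lambda\eps t}R\|_{L^2_t}\les\eps\delta .
\end{equation}
\end{prop}

\begin{proof}
The inviscid part of \eqref{W} is the compressible Euler system with density $\varrho/(1+b)$ and pressure $\varrho^{5/3}$. It transports $b$ and conserves the integral of
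$$\eta(W)=\frac{\varrho(|u|^2+b^2)}{2(1+b)}+\frac32(\varrho^{5/3}-1)-\frac52(\varrho-1)=\frac12\Big(|u|^2+\frac35p^2+b^2\Big)+O(|W|^3).$$
Since $\|W\|_{L^\infty}\les\eps^{\sigma/2}$, Proposition \ref{fluid} gives
$$\frac d{dt}\int\eta(W)+c\eps\|\nabla W\|^2\les DR+\eps^{1+\sigma/2}D^2 .$$
We multiply by $e^{2\lambda\eps t}$ and integrate. By \eqref{N}, \eqref{WU} and Lemma \ref{rem},
$$\sup_te^{2\lambda\eps t}\|W\|^2+\eps\cN^2\les\delta^2+(\lambda+\eps^{\sigma/2})\eps\cN^2+\eps\delta\cN .$$
For small $\lambda$, the terms containing $\cN$ are absorbed. Then \eqref{WU}, \eqref{da} and Lemma \ref{rem} give \eqref{en}.
\end{proof}

\subsection{Study of the incompressible part}
In this subsection and the next two, $u$ and $w$ stand for their horizontal parts. The component $u_3$ belongs to $z$.

\begin{prop}\label{slow}
We have $\|w\|_{H^1}\les\delta$, $\|z\|_Y\les\ell\eps^{4\sigma/5}$ and $\|\nabla w\|_*\les\ell$.
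\end{prop}

\begin{proof}
\textbf{Step 1: the scalars.} Let $f$ be $b$ or $u_3$. It solves $\partial_tf+u\cdot\nabla f=\eps\kappa'\Delta f+E_f$ with $\kappa'>0$. Fix an even integer $n\ge20/\sigma$ and put $\Theta=f^{n/2}$. By \eqref{rho} and integrations by parts,
$$\frac d{dt}\int\varrho\Theta^2+c\eps\|\nabla\Theta\|^2\les\eps\|\Theta\nabla p\|^2+\int|f|^{n-1}|E| .$$
By \eqref{prod}, $\|\Theta\nabla p\|\les\eps^{\sigma/4}\|\Theta\|_{H^1}$. H\"older's inequality and the embedding $H^1\subset L^n$ give
$$\int|f|^{n-1}|E|\les\|f\|_{L^n}^{n/2-1}\|\Theta\|_{H^1}\|E\|,\qquad\|\Theta\|^2\les\|f\|_{L^n}^{n-2}D^2 .$$
Therefore
$$\frac d{dt}\int\varrho f^n\les\|f\|_{L^n}^{n-2}\big(\eps D^2+\eps^{-1}\|E\|^2\big).$$
By \eqref{en}, the last factor has time integral $O(\delta^2)$. Hence $\|f\|_{L^n}\les\delta$. Bernstein's inequality and \eqref{bern} give $\|f\|_Y\les\eps^{-\sigma/5}\delta\le\ell\eps^{4\sigma/5}$.

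\textbf{Step 2: the vorticity.} Put $\tilde u=u/(1+b)$ and $\Omega=\curl\tilde u$. Dividing by $1+b$ turns the pressure force into a gradient:
$$\partial_t\tilde u+u\cdot\nabla\tilde u+\nabla\big(p-\tfrac{\eps\nu}3\dv u\big)=\eps\nu\Delta\tilde u+O\big(\eps|W||\nabla^2W|+\eps|\nabla W|^2+|E|\big).$$
Since $u\cdot\nabla\tilde u=\Omega\,(-u_2,u_1)+\frac12(1+b)\nabla|\tilde u|^2$, we get
$$\partial_t\Omega+\dv(\Omega u)=\eps\nu\Delta\Omega+\curl E',\qquad\|E'\|\les\eps(1+y)^2D+R/\ell .$$
With \eqref{rho}, this gives
$$\frac d{dt}\int\frac{\Omega^2}\varrho=2\int\frac\Omega\varrho\big(\eps\nu\Delta\Omega+\curl E'\big)-\int\frac{\Omega^2}{\varrho^2}\,\varsigma .$$
We integrate by parts in the terms containing $\Delta\Omega$, $\curl E'$ and $\Delta p$. We use $\|\Omega\|\les D$ and $\|\Omega\|_{L^\infty}+\|\nabla p\|_{L^\infty}\les1+y$. After absorbing $\eps\|\nabla\Omega\|^2$, we find
$$\frac d{dt}\int\frac{\Omega^2}\varrho\les\eps(1+y)^2D^2+\eps^{-1}\big(\|E'\|^2+\|E\|^2\big).$$
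By \eqref{N} and \eqref{en}, the right-hand side has time integral $O(\delta^2)$. So $\|\Omega\|\les\delta$.

Step 1 gives $\|\nabla b\|_{L^\infty}\les1$. Hence $\|\curl u\|\les\delta$ and $\|w\|_{H^1}\les\delta$. In particular $\|w\|_{L^n}\les\delta$, and the bound in $Y$ follows as in Step 1. Finally $\|\nabla w\|_{L^\infty}\les1$, so $\|\nabla w\|_*\les\delta^{1-\sigma/2}\le\ell$.
\end{proof}

\subsection{Study of the acoustic part}

\begin{prop}\label{sound}
We have $\|a\|\les\|\QQ U[h_{in}]\|+\ell\delta\les\eps^{7/8+\sigma}$.
\end{prop}

\begin{proof}
The letter $\cR$ stands for any matrix of products of Riesz transforms. Recall that $\|\partial_tz\|_{X^1}\les R/\eps$ and $\|\nabla z\|_*\les\eps^{-\sigma/4}D$.

\textbf{Step 1: the sound carried by the incompressible flow.} Let $\Pi=-\Delta^{-1}\dv\dv(w\otimes w)$ and $\Phi_1=(0,\Pi,0)$. Then $A\Phi_1=-\QQ B(z,z)$ and $B(\Phi_1,z)=0$. By \eqref{W},
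$$\partial_tw=-\PP\dv(w\otimes w)+\mathsf n,\qquad\mathsf n=\eps\nu\Delta w-\PP\big(\curl w\,(-a_{u,2},a_{u,1})+b\nabla a_p-E_u\big).$$
Accordingly $\partial_t\Pi=\Pi_1+\Pi_2$, with $\Pi_1=\cR(w\otimes\PP\dv(w\otimes w))$ and $\Pi_2=\cR(w\otimes\mathsf n)$. Write $w\Delta w=\dv(w\nabla w)-\nabla w\nabla w$. Then Proposition \ref{slow} and \eqref{prod} give
\begin{equation}\label{Pi2}
\|\Pi_2\|_{H^{-1}}\les\|w\|_{L^\infty}\big(\ell\|\nabla a\|+\|E\|\big)+\eps\ell D\les\eps^{1+\sigma/4}\|\nabla a\|+R .
\end{equation}

The other purely incompressible sources are removed by a second correction:
$$\Phi_2=A^{-1}\QQ\big[\eps q(\nabla z)-B(z,\Phi_1)-(0,\Pi_1,0)\big],\qquad\Phi=\Phi_1+\Phi_2 .$$
Thus $A\Phi_2$ is a sum of terms $\eps\cR(\nabla z\nabla z)$ and $\cR(z\,\Xi)$, where $\Xi=\nabla\cR(w\otimes w)$. We have $\|\Xi\|\les\ell\|\nabla w\|$ and $\|\Xi\|_*\les\ell\|\nabla w\|_*$. Since $D\les\delta/\ell$, it follows that
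\begin{equation}\label{Phi}
\|\Phi_2\|_{H^1}\les\eps D,\qquad\|\Phi\|_{H^1}\les\ell\min(\delta,D),\qquad\|\nabla\Phi\|_*\les\ell\|\nabla z\|_* .
\end{equation}

To estimate $\partial_t\Phi_2$, write $z\,\partial_t\Xi=\nabla(z\cR(w\partial_tw))-\nabla z\,\cR(w\partial_tw)$. The first piece is $O(R)$ in $H^{-1}$. By \eqref{prod}, the second piece, $\partial_tz\,\Xi$ and $\eps\nabla z\nabla\partial_tz$ are all $O(\ell\|\nabla z\|_*\|\partial_tz\|_{X^1})$ in $H^{-1}$. Hence
\begin{equation}\label{dPhi}
\partial_t\Phi_2=\Phi'+\Phi'',\qquad\|\Phi'\|\les R,\qquad\|\Phi''\|\les\eps^{-\sigma/4}DR/\ell .
\end{equation}

\textbf{Step 2: the free sound.} The field $\alpha=a-\Phi$ has zero mean and solves
$$\partial_t\alpha+A\alpha=\eps\cV\alpha-F_0+F_1+F_2,$$
where
\begin{align*}
F_0&=\QQ\big[B(z,\alpha)+B(\alpha,z)+B(\alpha,\alpha)\big],\\
F_1&=\QQ\big[\tilde E+\eps q(\nabla W)-\eps q(\nabla z)-B(z,\Phi_2)-B(a,\Phi)-B(\Phi,\alpha)\big]\\
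&\qquad+\eps\cV\Phi-(0,\Pi_2,0)-\Phi',\\
F_2&=-\QQ B(\Phi_2,z)-\Phi'' .
\end{align*}
We estimate $F_1$ in $H^{-1}$ with \eqref{prod} and \eqref{Phi}.
\begin{itemize}
\item The difference of the two terms in $q$ is $O(\eps^{1+\sigma/4}\|\nabla a\|)$.
\item The terms $B(z,\Phi_2)$ and $\eps\cV\Phi$ are $O(\ell^3D)$.
\item The terms $B(a,\Phi)$ and $B(\Phi,\alpha)$ are $O(\ell\delta(\|\nabla a\|+\|\nabla\alpha\|))$.
\end{itemize}
Also $\eps\|\nabla a\|\les\eps\|\nabla\alpha\|+R$ and $\|B(\Phi_2,z)\|\les\eps^{1-\sigma/4}D^2$. The only derivative of $z$ that appears in $\QQ B(\alpha,z)$ is $\nabla w$. With \eqref{Pi2} and \eqref{dPhi}, we conclude that
\begin{equation}\label{F}
\|F_0\|\les\ell(1+y)\|\nabla\alpha\|,\quad\|F_1\|_{H^{-1}}\les R+\eps^{1+\sigma/4}\|\nabla\alpha\|,\quad\|F_2\|\les\eps^{-\sigma/4}DR/\ell .
\end{equation}

\textbf{Step 3: the modified energy.} Write $\alpha=(\zeta,\phi,0)$, where $\zeta$ is a gradient. Integrations by parts give
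$$(F_0,\alpha)=\int b\,\zeta\cdot\nabla\phi+\Big(\frac25\bar p\phi-w\cdot\zeta-\frac12|\zeta|^2+\frac1{10}\phi^2\Big)\dv\zeta .$$
This is too large to be absorbed by the viscosity. However, for frozen $z$, it is exactly the derivative of
$$\mathcal C=\int-\frac12b|\zeta|^2-\frac3{25}\bar p\phi^2+\frac35\phi\,w\cdot\zeta+\frac3{10}\phi|\zeta|^2+\frac1{25}\phi^3$$
along the linear flow $\partial_t\zeta=-\nabla\phi$, $\partial_t\phi=-\frac53\dv\zeta$.

Put $\cH=\frac12(\alpha,\alpha)+\mathcal C$, and let $Z$ denote any component of $z$ or $\alpha$. By \eqref{Phi} and Morrey's inequality, $\|Z\|_{L^\infty}+\|\nabla Z\|_*\les\eps^{-\sigma/4}D\les\eps^{\sigma/2}$. Hence
$$\cH\simeq\|\alpha\|^2,\qquad\|Z\alpha\|_{H^1}\les\eps^{\sigma/2}\|\nabla\alpha\|,\qquad\|Z\alpha\|\les\eps^{-\sigma/4}D\|\alpha\|.$$
The derivative of $\cH$ equals $(\eps\cV\alpha+F_1+F_2,\alpha)$, plus terms of the two forms
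$$\int\partial_tz\,\alpha\,\alpha\qquad\text{and}\qquad\int Z\alpha\,(\eps\cV\alpha-F_0+F_1+F_2).$$
By Ladyzhenskaya's inequality, the first form is $O(\eps^{-1}R\|\alpha\|\|\nabla\alpha\|)$. By \eqref{F}, the term containing $F_0$ obeys the same bound multiplied by $\eps^{-\sigma/4}$. The terms containing $\eps\cV\alpha$ and $F_1$ are estimated by the duality between $H^1$ and $H^{-1}$. Young's inequality then gives
$$\frac{d\cH}{dt}\les\eps^{-1}R^2+\|F_2\|\|\alpha\|+\eps^{-3-\sigma/2}R^2\|\alpha\|^2 .$$
By \eqref{en},
$$\int\eps^{-1}R^2\les\eps\delta^2,\qquad\int\|F_2\|\les\eps^{-\sigma/4}\delta^2\le\ell\delta,\qquad\int\eps^{-3-\sigma/2}R^2\les\eps^{-1-\sigma/2}\delta^2\le1 .$$
Gr\"onwall's lemma yields $\|\alpha\|\les\|\alpha(t_0)\|+\ell\delta$. We conclude with \eqref{Phi}, \eqref{WU} and \eqref{lay}.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
The Strichartz estimates for the wave equation \cite{GV} and finite speed of propagation give, for $f=\QQ f$ and $s>3/4$,
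$$\|e^{-tA}f\|_{L^4(0,1;L^\infty(\T^2))}\les\|f\|_{H^s}.$$
We apply this to $a_\flat$, with $s=\frac34+\frac\sigma{10}$.

Write $B(W,W)=B(z,z)+B(a,z)+B(W,a)$, and use $W\nabla a=\nabla(Wa)-a\nabla W$ in the last term. By Proposition \ref{slow},
$$\|(\partial_t+A)a_\flat\|\les M^2(1+y)\|a\|+\ell\delta+R/\ell .$$
On an interval $I$ of length at most $1$, Duhamel's formula and Proposition \ref{sound} give
$$\|a_\flat\|_{L^4(I;L^\infty)}\les(M/\ell)^sM^2\eps^{7/8+\sigma}\le M^3\ell\,\eps^{19\sigma/20}.$$
By \eqref{bern}, $\|a\|_{L^4(I;Y)}\les\ell\eps^{3\sigma/4}$. With Proposition \ref{slow}, \eqref{WU} and \eqref{en}, we obtain
$$\|y\|_{L^4(I)}\les\eps^{3\sigma/4},\qquad\|g\|_{X^m}\les\ell\eps^\sigma .$$
This strictly improves \eqref{H}, which holds for $t_1$ close to $t_0$. By continuity and Lemma \ref{layer}, the solution is global and \eqref{H} holds for every $t_1$. The decay estimate follows from \eqref{en}, \eqref{neg} and \eqref{lay}. \qed

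\subsection{Proof of Theorem \ref{th2}}
Let $\|\varphi\|_{C^2}=1$, and test \eqref{W} against $\varphi$. Since $a_u$ is a gradient and $\dv\varphi_u=0$,
$$(B(W,W),\varphi)=(B(z,z),\varphi)+\mathcal T(a,z),$$
where $\mathcal T(a,z)$ is a sum of terms $\int a\,\nabla z\,\varphi$. An integration by parts gives $|\mathcal T(A^{-1}f,z)|\les\|f\|\|z\|$.

We insert $a=A^{-1}(\QQ\dot W-\partial_ta)$ and integrate by parts in time. By \eqref{en}, $\int_{t_0}^\infty R\les\ell\delta$. Hence, for all $t$,
$$\Big|\int_{t_0}^t\mathcal T(a,z)\Big|\les\delta^2+\delta\int_{t_0}^\infty\|\dot W\|\les\delta^2/\ell .$$
Since $\ell\le\delta/\ell$, we also have $\int|(E,\varphi)|\les\int(\eps D^2+R)\les\delta^2/\ell$.

By \eqref{WU} and \eqref{neg}, $\|z-\PP U[h]\|\les\min(\delta^2/\ell,\ell(1+y)D)$. So replacing $z$ by $\PP U[h]$ in the integrated equation costs
$$C\delta^2/\ell+C\int_{t_0}^\infty\ell(1+y)D\,(D+\eps)\,dt\les\delta^2/\ell .$$
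By \eqref{lay}, the interval $[0,t_0]$ contributes $O(\ell\delta)$. Dividing by $\delta$ proves (1).

By Proposition \ref{slow} and \eqref{lay}, the horizontal part of $w_\eps$ stays within $O(\eps^\sigma)$ in $L^2$ of a fixed ball of $H^1$. By (1), it is asymptotically equicontinuous in $H^{-4}$, uniformly on $[0,\infty)$. Ascoli's theorem gives the compactness in (2), and we pass to the limit in (1). \qed

\section{Resonant sound waves and shocks: proof of Theorem \ref{th3}}\label{s5}

\subsection{Description of the averaged system}
We conjugate \eqref{W} by $e^{tA}$ and keep the terms that do not oscillate in $t$. A \emph{mode} $(n,\omega)$, with $n\in\Z\setminus\{0\}$ and $\omega\in\cP$, is the eigenvector $e^{in\omega\cdot x}\mathbf e_\omega$ of $A$. Its eigenvalue is $ic_sn|\omega|$. Let $z$ have zero mean.

\emph{Incompressible outputs.} The interactions of $z$ with $a$ oscillate. The field $\PP B(a,a)$ reduces to a multiple of $\int a_p\dv a_u$. This is a time derivative along the linear flow, so it has zero average. Only $\PP B(z,z)$ remains.

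\emph{Acoustic outputs.} The term $\QQ B(z,z)$ oscillates. Three modes resonate when a sum of two null vectors $n_i(|\omega_i|,\omega_i)$ is null. This forces the three directions to be equal. The component of $B(a_\omega\mathbf e_\omega,a_\omega\mathbf e_\omega)$ along $\mathbf e_\omega$ is $\frac43|\omega|a_\omega\partial_\theta a_\omega$.

Through $z$, the mode $(n',\omega')$ acts on the mode $(n,\omega)$ when $n'|\omega'|=n|\omega|=:\Lambda$. With $j=n\omega-n'\omega'$ and $\mathsf c=\hat\omega\cdot\hat\omega'$, the coefficient is
$$\frac i2\Big(\Lambda(1+\mathsf c)\,w[j]\cdot\hat\omega'+c_s\Lambda\mathsf c\,b[j]+(j\cdot\hat\omega')\,w[j]\cdot\hat\omega\Big).$$
Since $w[j]\cdot\hat\omega=w[j]\cdot\hat\omega'$ and $j\cdot\hat\omega'=\Lambda(\mathsf c-1)$, this is the coefficient in \eqref{K}. The formula shows that $\cK_z$ is skew-symmetric and commutes with $\Delta$.

Finally, $\cV$ averages to $\varkappa\Delta$ on sound waves, where $\varkappa=(2\nu+\kappa)/3$. So the averaged system consists of \eqref{NSF}, and of \eqref{RS} with the viscosity $\frac\eps\delta\varkappa\Delta$.

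\subsection{Clusters of directions}
Consider two distinct modes with $n|\omega|=n'|\omega'|$, and let $j=n\omega-n'\omega'$. Then $2n\,\omega\cdot j=|j|^2=-2n'\omega'\cdot j$. Hence $\hat\omega'$ is the mirror image of $\hat\omega$ in $j^\perp$, and
\begin{equation}\label{res}
0<|\omega\cdot j|\le|j|^2,\qquad|n\omega|=|n'\omega'|\le|j|^2\min(|\omega|,|\omega'|).
\end{equation}

\begin{lemma}\label{cluster}
There is a partition of $\cP$ into finite clusters such that $|n\omega|\le2^{10}|j|^{12}$ whenever $\omega$ and $\omega'$ above lie in different clusters.
\end{lemma}

\begin{proof}
We view $\Z^2$ inside $\Z^3$. Join $\omega$ and $\omega'$ by an edge with label $j$ if they carry two such modes with $2|j|\le\min(|\omega|,|\omega'|)^{1/10}$. The clusters are the connected components of this graph. The inequality then follows from \eqref{res}, and it remains to prove that the components are finite.

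A neighbour of $\omega$ is determined by the line spanned by the label. So every vertex has finitely many neighbours. Call $\omega$ \emph{inner} if it has at least two. It then has two non-parallel labels $j_1,j_2$. Put $\zeta=j_1\wedge j_2$ and $\mathsf L=|\omega|^{1/10}\ge2$. Since $\omega\wedge\zeta=(\omega\cdot j_2)j_1-(\omega\cdot j_1)j_2$, we have
$$1\le|\zeta|\le\mathsf L^2,\qquad0<|\hat\omega\wedge\zeta|\le\mathsf L^{-7}.$$

For every unit vector $\mathbf n$ and every $j$,
\begin{equation}\label{wedge}
|\zeta\cdot j|\le|\mathbf n\wedge\zeta||j|+|\mathbf n\cdot j||\zeta| .
\end{equation}
Take $\mathbf n=\hat\omega$, and let $j$ be a label at $\omega$. Then $|\zeta\cdot j|\le2\mathsf L^{-6}<1$, so $\zeta\cdot j=0$. The reflection in $j^\perp$ therefore fixes $\zeta$. Hence $|\hat\omega'\wedge\zeta|=|\hat\omega\wedge\zeta|$ for every neighbour $\omega'$.

By \eqref{res}, $\mathsf L^8\le|\omega'|\le\mathsf L^{12}$. So a label $j'$ at $\omega'$ satisfies $|j'|\le\mathsf L^{6/5}$ and $|\hat\omega'\cdot j'|\le\mathsf L^{-28/5}$. Then \eqref{wedge} with $\mathbf n=\hat\omega'$ gives $|\zeta\cdot j'|<1$, and again $\zeta\cdot j'=0$.

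Thus two adjacent inner vertices have the same axis $\R\zeta$ and make the same angle with it. The sine $s$ of this angle satisfies $0<s\le|\omega|^{-7/10}$. The inner vertices of a component form a connected set, so they all satisfy $|\omega|\le s^{-10/7}$ with one value of $s$. They are finitely many, and therefore the component is finite.
\end{proof}

Write $\cK_z=\cK^{\rm in}+\cK^{\rm out}$, where $\cK^{\rm in}$ keeps the interactions within clusters. Both parts are skew-symmetric and commute with $\Delta$. For a given $j$, each mode has at most one partner, and the coefficient is $O(|n\omega||z[j]|)$. Summing over $j$, Lemma \ref{cluster} and \eqref{res} give
\begin{equation}\label{smooth}
\|\cK^{\rm out}a\|_{H^3}\les\|z\|_{H^{62}}\|a\|_{H^{-1}},\qquad\|(\cK_za)_\omega\|_{H^3(\T)}\le C_\omega\|z\|_{H^{62}}\|a\|_{H^{-1}} .
\end{equation}

\subsection{Vanishing viscosity in the resonant system}

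\begin{prop}\label{visc}
Let $z\in C([0,T];H^{62})$ and $a^0=\QQ a^0\in H^2$. Then \eqref{RS} has at most one entropy solution with datum $a^0$.

Let $a^\eps$ be smooth in $x$ and solve, on $[0,T_\eps]\subset[0,T]$,
$$\partial_\tau a^\eps_\omega+\tfrac23|\omega|\partial_\theta(a_\omega^\eps)^2+(\cK_{z^\eps}a^\eps)_\omega=\nu_\eps|\omega|^2\partial_\theta^2a^\eps_\omega+f^\eps_\omega ,$$
where $z^\eps=\PP z^\eps$. Assume that $0<\nu_\eps\to0$, $f^\eps\to0$ in $L^1_\tau H^2$, $z^\eps-z\to0$ in $L^\infty_\tau H^{62}$, and $a^\eps(0)\to a^0$ in $H^2$. Then $\sum_\omega\|a^\eps_\omega\|_{L^\infty}$ is bounded, uniformly in $\tau$ and in small $\eps$. If $T_\eps=T$, then $a^\eps$ converges in $C([0,T];L^2)$ to an entropy solution.
\end{prop}

\begin{proof}
For a finite union of clusters $\cP_0$, let $a^\sharp$ be the part of $a$ with directions outside $\cP_0$. The operator $\cK^{\rm in}$ commutes with $a\mapsto a^\sharp$.

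\textbf{Step 1: all but finitely many directions stay smooth.} The energy identity shows that $\|a^\eps\|$ is bounded. The one-dimensional Sobolev inequality gives $|\omega|\|\partial_\theta a_\omega\|_{L^\infty}\les\|\Delta a^\sharp\|$ for $\omega\notin\cP_0$. Since $\cK^{\rm in}$ is skew-symmetric and commutes with $\Delta$, we get, in the norm of the scalar product $(\cdot,\cdot)$,
$$\frac d{d\tau}\|\Delta a^{\eps\sharp}\|\les\|\Delta a^{\eps\sharp}\|^2+\|(\cK^{\rm out}a^\eps)^\sharp\|_{H^2}+\|f^\eps\|_{H^2}.$$
By \eqref{smooth}, the middle term is $O(1/\min_{\omega\notin\cP_0}|\omega|)$. So for every $\eta>0$ we can choose $\cP_0$ such that $\|a^{\eps\sharp}\|_{H^2}\le\eta$ on $[0,T_\eps]$ for small $\eps$. Since $d\le3$, we also have $\sum_{\omega\notin\cP_0}\|a^\eps_\omega\|_{L^\infty}\les\eta$.

\textbf{Step 2: each direction has bounded variation.} For fixed $\omega$, the profile $a^\eps_\omega$ solves a viscous Burgers equation. By \eqref{smooth}, its source is bounded in $L^1_\tau W^{1,1}$. So it is bounded in $L^\infty_\tau BV$, and in $L^\infty$ because it has zero mean. With Step 1, this proves the uniform bound.

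The equation gives equicontinuity in a negative Sobolev space, hence compactness of $a^\eps_\omega$ in $C_\tau L^2$. By Step 1, $a^\eps$ is compact in $C_\tau L^2$. Along a convergent subsequence the sources converge, by \eqref{smooth}. So every limit is an entropy solution.

\textbf{Step 3: uniqueness.} Let $\tilde a$ be the difference of two entropy solutions with the same datum. Choose $\cP_0$ containing their exceptional directions, and put
$$\mathsf d=\sum_{\omega\in\cP_0}\|\tilde a_\omega\|_{L^1(\T)}+\|\tilde a^\sharp\| .$$
Since $L^1(\T)\subset H^{-1}(\T)$, we have $\|\tilde a\|_{H^{-1}}\les\mathsf d$. For $\omega\in\cP_0$, Kruzhkov's estimate \cite{Kr} and \eqref{smooth} give
$$\|\tilde a_\omega(\tau)\|_{L^1}\le\int_0^\tau\|(\cK_z\tilde a)_\omega\|_{L^1}\le C\int_0^\tau\mathsf d .$$
Outside $\cP_0$, the quantities $|\omega|\partial_\theta a_\omega$ are uniformly bounded for both solutions, and $\cK^{\rm in}$ is skew-symmetric. Hence
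$$\frac d{d\tau}\|\tilde a^\sharp\|\le C\|\tilde a^\sharp\|+C\|\cK^{\rm out}\tilde a\|\le C\mathsf d .$$
Gr\"onwall's lemma gives $\mathsf d=0$. It follows that the whole family $a^\eps$ converges.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}
We use Section \ref{s3} with $\sigma=1/8$ and $\lambda=0$. The exponent $\gamma\le1/20$ is chosen below, and then $m\ge64+1/(2\gamma)$. Put $K=\eps^{-2\gamma}$ and $N=K^2$. Constants may now depend on $T$, $z$ and $h_*$. The exponent in $N^C$ is absolute: it depends neither on $\gamma$ nor on $m$.

Let $t_1\le t_0+T/\delta$ be the largest time up to which \eqref{H} holds and
\begin{equation}\label{boot}
\|U\|_{L^\infty}\le\eps^{-\gamma/2}\delta .
\end{equation}

\textbf{Step 1: reduction to finitely many modes.} By \eqref{dc}, $\|\langle\nabla/K\rangle^mg\|\les K\delta$. Hence $\|g\|_{X^m}\les\eps^{1-3\gamma}$ and $y\les\eps^{1/2-7\gamma}$, which strictly improves \eqref{H}.

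We also get $D\les K^2\delta$ and $\cN\les K^2\delta^{1/2}$. Lemma \ref{rem} and Proposition \ref{fluid} then give
$$\int_{t_0}^{t_1}\|E\|_{H^{-2}}\les\int_{t_0}^{t_1}(R+\eps D^2)\les K^4\delta^{3/2}.$$
Let $W_N$ be the Fourier truncation of $W$ to $|\xi|\le N$. By Moser's inequalities, $\|\langle\nabla/K\rangle^{m-1}W\|\les K\delta$. So $\|W-W_{N/2}\|_{H^2}\les K^{6-m}\delta\le\eps\delta$. Therefore
$$\partial_tW_N+AW_N+B(W_N,W_N)=\eps\cV W_N+E_N,\qquad\int_{t_0}^{t_1}\|E_N\|_{H^{62}}\les N^C\delta^{3/2}.$$

\textbf{Step 2: averaging.} Put $\tau=\delta(t-t_0)$ and $Z(\tau)=\delta^{-1}e^{tA}W_N(t)$. Expanding in eigenvectors of $A$, we obtain
$$\partial_\tau Z=\sum_\varpi e^{i\varpi t}\mathsf F_\varpi(Z)+f,\qquad\|f\|_{L^1_\tau H^{62}}\les N^C\delta^{1/2}.$$
There are $O(N^C)$ frequencies $\varpi$. Each $\mathsf F_\varpi$ is a linear plus a quadratic map with coefficients $O(N^C)$, and $\mathsf F_0$ is the averaged vector field. In particular $\|\partial_\tau Z\|_{L^1_\tau L^2}\les N^C$.

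Each number $\varpi/c_s$ has the form $\pm\sqrt{n_1}\pm\sqrt{n_2}\pm\sqrt{n_3}$, with integers $0\le n_i\le4N^2$. It is an algebraic integer of degree at most $8$, and its conjugates are at most $6N$ in modulus. So $|\varpi|\gtrsim N^{-7}$ if $\varpi\ne0$. Let $Z^\eps=z^\eps+a^\eps$ be the part with zero mean of
$$Z-\delta\sum_{\varpi\ne0}(i\varpi)^{-1}e^{i\varpi t}\,\mathsf F_\varpi(Z).$$
By \eqref{neg} and $\Psi'(0)=I$, the mean of $Z$ is $O(K^2\delta)$. Hence $\|Z^\eps-Z\|_{H^{62}}\les N^C\delta$. Differentiating, we see that $Z^\eps$ solves the averaged system with a source of size $O(N^C\delta^{1/2})$ in $L^1_\tau H^{62}$. By \eqref{lay}, $Z^\eps(0)$ differs from the truncation of $U[h_{in}]/\delta$ by $O(N^C\delta^{1/2})$ in $H^{62}$.

We now fix $\gamma$ so small that $N^C\delta^{1/2}\to0$.

\textbf{Step 3: conclusion.} The field $z^\eps$ solves \eqref{NSF} with a vanishing viscosity and a vanishing source, and $z^\eps(0)\to z(0)$ in $H^{62}$. Since $z\in C([0,T];H^{64})$, the usual energy estimate for $z^\eps-z$ gives $z^\eps-z\to0$ in $L^\infty_\tau H^{62}$.

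Proposition \ref{visc} thus applies to $a^\eps$. Since $e^{-tA}$ only translates the profiles,
$$\|W\|_{L^\infty}\les\delta\Big(1+\|z^\eps\|_{L^\infty}+\sum_\omega\|a^\eps_\omega\|_{L^\infty}\Big)\les\delta .$$
Hence $\|U\|_{L^\infty}\les\delta+\eps K^4\delta\les\delta$, which strictly improves \eqref{boot}. By Lemma \ref{layer} and continuity, $t_1=t_0+T/\delta$ for small $\eps$.

Proposition \ref{visc} now gives assertion (1), and $Z\to z+a$ in $C([0,T];L^2)$. By \eqref{WU} and \eqref{neg}, $\|W_N-U[h]\|=o(\delta)$. The limit is continuous in time and $\delta t_0\to0$, so the shift by $t_0$ is harmless. The interval $[0,t_0]$ is covered by \eqref{lay}. This proves assertion (2). \qed

\end{document}
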